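\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\HP}{\mathbb{H}P}
\newcommand{\CaP}{\mathrm{Ca}P}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\newcommand{\av}{\overline{\Scal}}

\numberwithin{equation}{section}

\begin{document}

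\title{Manifolds with pointwise almost $1/4$-pinched flag curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in each dimension there is an $\eps>0$ such that a complete nonflat manifold with $\frac{1-\eps}{4}$-pinched flag curvature is diffeomorphic to a finite quotient of a compact rank one symmetric space. The hypothesis is purely pointwise. This removes the global curvature bounds from theorems of Petersen and Tao and of Ni and Wilking, and answers a question of the latter authors. The main step works for every pinching constant $\lambda\ge\frac15$: a complete nonflat manifold with $\lambda$-pinched flag curvature is compact, and the Ricci flow turns its pointwise pinching into a uniform global pinching. Finiteness theorems follow.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a connected Riemannian manifold of dimension $n\ge4$, with curvature operator $\Rm$ and sectional curvature $K$. Given $0<\lambda\le1$, one says that \emph{$(M,g)$ has $\lambda$-pinched flag curvature} if
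\begin{equation}\label{eq:flag}
K(\sigma_1)\ge\lambda K(\sigma_2)\ge 0
\end{equation}
whenever the planes $\sigma_1,\sigma_2\subset T_xM$ have a line in common. This is weaker than pointwise $\lambda$-pinching of the sectional curvature, which asks for \eqref{eq:flag} for all pairs of planes in $T_xM$. Neither condition compares the curvature at different points.

Brendle and Schoen \cite{BS1,BS2} classified compact manifolds with pointwise $1/4$-pinched sectional curvature. They showed that nonnegative complex sectional curvature is preserved by the Ricci flow, and, using \cite{BW}, that a compact manifold with positive complex sectional curvature is diffeomorphic to a spherical space form. Flag pinching was treated in dimension four by Andrews and Nguyen \cite{AN}, and in general in \cite{NW}.

\begin{theorem*}[Ni--Wilking]
An algebraic curvature operator with $1/4$-pinched flag curvature has nonnegative complex sectional curvature. A compact nonflat manifold with $1/4$-pinched flag curvature is locally symmetric of rank one or diffeomorphic to a spherical space form.
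\end{theorem*}

Below one quarter the known results in general dimensions need a global hypothesis. Berger \cite{B}, Abresch and Meyer \cite{AM}, and Petersen and Tao \cite{PT} assume that $\frac14-\eps\le K\le1$. The last of these papers shows, for some $\eps=\eps(n)$, that such a manifold is diffeomorphic to a compact rank one symmetric space if it is simply connected. Ni and Wilking \cite[Theorems 6.2 and 6.4]{NW} assume $\frac{1-\eps}4$-pinched flag curvature together with $1\le\Scal\le C$. Their $\eps$ depends on $C$, and they ask, in odd dimensions, whether this dependence can be removed \cite[Remark 6.3]{NW}. For manifolds we remove it in all dimensions, and we drop compactness too.

\begin{theorem}\label{main}
For each $n\ge4$ there is an $\eps>0$ with the following property. Let $(M^n,g)$ be a complete nonflat manifold with $\frac{1-\eps}{4}$-pinched flag curvature. Then $M$ is diffeomorphic to a spherical space form, or to the quotient of $\CP^{n/2}$, $\HP^{n/4}$ or $\CaP^2$ by a finite group of isometries acting freely.
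\end{theorem}

To our knowledge this is new even under pointwise pinching of the sectional curvature. The odd dimensional theorem of \cite{NW} is stated for orbifolds, and the scalar curvature bound can be dropped in that generality.

\begin{theorem}\label{orbifold}
For each odd $n\ge5$ there is an $\eps>0$ such that every compact nonflat Riemannian $n$-orbifold with $\frac{1-\eps}{4}$-pinched flag curvature carries a metric of constant positive curvature.
\end{theorem}

Both theorems are proved in Section 5. They rest on an a priori estimate which holds well below one quarter. Put
\[
\Lambda=\frac1\lambda,\qquad q=\Bigl(\frac{n-1}{n-3+2\Lambda}\Bigr)^{1/2},
\]
and call $\lambda$ \emph{admissible} in dimension $n$ if
\begin{equation}\label{eq:adm}
2\sqrt{\Lambda-1}<(1+\sqrt3)(1+q).
\end{equation}
This condition is open in $\lambda$, and it persists when $\lambda$ or $n$ increases. It holds for $\lambda\ge\frac15$ if $n\ge4$, for $\lambda\ge\frac2{11}$ if $n\ge5$, and for $\lambda\ge\frac18$ if $n$ is large.

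\begin{theorem}\label{global}
Let $\lambda$ be admissible and $0<\lambda'<\lambda$. There are $T,C>0$, depending only on $n,\lambda,\lambda'$, such that the following holds for every complete nonflat $(M^n,g)$ with $\lambda$-pinched flag curvature.
\begin{enumerate}
\item[(i)] $M$ is compact.
\item[(ii)] Let $D=\diam(M,g)$. The Ricci flow starting at $g$ exists on $[0,TD^2]$ and has $\lambda'$-pinched flag curvature there. At time $TD^2$ it satisfies $0<\max\Scal\le C\min\Scal$.
\end{enumerate}
\end{theorem}

Part (i) is proved in Section 3. It is a Bonnet--Myers theorem of the type conjectured by Hamilton. The closest result is that of Deruelle, Lee, Schulze, Simon and Topping \cite{DLSST}, who show that complete PIC1 pinched manifolds are flat or compact. Their hypothesis follows from \eqref{eq:flag} when $\lambda>\frac14$, but not when $\lambda\le\frac14$. For other recent work on pointwise pinching see \cite{GLZ,Ge}.

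Part (ii) is proved in Section 4, along with the following consequence.

\begin{corollary}\label{finite}
In a fixed dimension $n\ge4$, each of the following classes of complete nonflat manifolds contains only finitely many diffeomorphism types:
\begin{enumerate}
\item[a)] for even $n$, those with $\lambda$-pinched flag curvature, where $\lambda$ is a fixed admissible constant;
\item[b)] for odd $n$, the simply connected ones with $\frac{n-3}{4n-9}$-pinched flag curvature.
\end{enumerate}
\end{corollary}

The difficulty is that pointwise pinching puts no evident limit on the concentration of curvature, so the Ricci flow might not exist for a definite time. We rule out concentration as follows. Since the Einstein tensor is divergence free, its largest eigenvalue is an invariant density for a uniformly elliptic operator in nondivergence form. A two point maximum principle compares the diffusion of this operator with the heat flow. This gives a subcritical Morrey estimate for $\Scal$, with no lower bound on the volume.

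Invariant densities of such operators were studied by Fabes and Stroock \cite{FS}, and nondivergence equations under $K\ge0$ by Cabr\'e \cite{Ca}. The doubling of variables, with test directions given by square roots of the coefficients, comes from the theory of viscosity solutions \cite{IL}; see \cite{A} for geometric applications. Ricci flow smoothing under integral curvature bounds has been carried out in other settings, for instance in \cite{L}. The limiting argument of Section 5 follows \cite{PT} and \cite[Section 6]{NW}.

\section{Pinched flag curvature and the Einstein tensor}

Let $\cC_\lambda$ be the closed convex cone of algebraic curvature operators satisfying \eqref{eq:flag}. Given two planes, there is a third which meets both nontrivially. Hence
\begin{equation}\label{eq:square}
K_{\min}\ge\lambda^2K_{\max}\qquad\text{on }\cC_\lambda.
\end{equation}
In particular a nonzero element of $\cC_\lambda$ has positive sectional curvature, and it lies in the interior of $\cC_{\lambda'}$ for every $\lambda'<\lambda$.

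Let $E=\frac12\Scal\, g-\Ric$ be the Einstein tensor and let $w$ be its largest eigenvalue. Choose an orthonormal basis $e_1,\dots,e_n$ of eigenvectors of $\Ric$, with eigenvalues $r_1\le\dots\le r_n$, and write $K_{ij}=K(e_i\wedge e_j)$. The eigenvalues of $E$ are
\[
E_i=\tfrac12\Scal-r_i=\sum_{j<l,\ j,l\ne i}K_{jl}\ge0,
\]
and $w=E_1$ satisfies
\begin{equation}\label{eq:w}
\tfrac{n-2}{2n}\Scal\le w\le\tfrac12\Scal.
\end{equation}

\begin{lemma}\label{eigen}
If $0\neq\Rm\in\cC_\lambda$, then for all $i$
\[
r_i-r_1\le\frac{(n-2)(\Lambda-1)}{n-1}\,r_1\qquad\text{and}\qquad E_i\ge q^2w.
\]
In particular $\Ric\ge\frac{\lambda}{n}\Scal\,g$.
\end{lemma}

\begin{proof}
Fix $i\ne1$ and let $j,l$ run over the remaining $n-2$ indices. Put
\[
k_1=\sum_jK_{1j},\qquad k_i=\sum_jK_{ij},\qquad F=\sum_{j<l}K_{jl},\qquad \tau=\frac{\Lambda-1}{n-1}.
\]
By \eqref{eq:flag} we have $K_{ij}\le\Lambda\min(K_{1i},K_{1j})\le\tau K_{1i}+(\Lambda-\tau)K_{1j}$. Since $\Lambda-\tau=1+(n-2)\tau$, summation over $j$ gives
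\[
r_i=K_{1i}+k_i\le(1+(n-2)\tau)(K_{1i}+k_1)=(1+(n-2)\tau)\,r_1.
\]
This is the first inequality, and it implies $\Scal\le n\Lambda r_1$.

Next, $k_1\ge\lambda k_i$, and summing $K_{jl}\ge\frac\lambda2(K_{ij}+K_{il})$ gives $F\ge\frac{(n-3)\lambda}{2}k_i$. Therefore
\[
\frac{E_i}{w}=\frac{F+k_1}{F+k_i}\ge\frac{F+\lambda k_i}{F+k_i}\ge\frac{(n-1)\lambda}{(n-3)\lambda+2}=q^2.\qedhere
\]
\end{proof}

From now on we fix
\[
\gamma=\Bigl(\frac{n-1}{n-2}\Bigr)^2,\qquad\theta=\gamma-1.
\]
Admissibility enters only through the next lemma, whose point is that $\kappa<1$.

\begin{lemma}\label{key}
If $\lambda$ is admissible, there is a $\kappa=\kappa(n,\lambda)\in(0,1)$ such that for $0\ne\Rm\in\cC_\lambda$ the eigenvalues $a_i=E_i/w$ of $E/w$ satisfy
\begin{equation}\label{eq:key}
q^2\le a_i\le1,\qquad\sum_{i=1}^n\bigl(\sqrt\gamma-\sqrt{a_i}\bigr)^2\le2\kappa\theta.
\end{equation}
\end{lemma}

\begin{proof}
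The bounds on $a_i$ come from Lemma \ref{eigen}. Put
\[
b_i=1-a_i=\frac{r_i-r_1}{w},\qquad c_i=1-\sqrt{a_i},\qquad y=\frac{(n-2)r_1}{2w}.
\]
From $\Scal=2w+2r_1$ we get $\sum b_i=2(1-y)$, so $0\le y\le1$. Lemma \ref{eigen} gives $b_i\le\frac{2(\Lambda-1)}{n-1}y$ and $c_i\le b_i/(1+q)$. Hence
\[
(n-1)\sum c_i^2\le Ay(1-y),\qquad\text{where }A=\frac{4(\Lambda-1)}{(1+q)^2}.
\]
Let $\beta=\frac1{n-2}$, so that $\sqrt\gamma=1+\beta$ and $2\theta=4\beta+2\beta^2$. Using $2c_i=b_i+c_i^2$ we find
\begin{align*}
2\theta-\sum(\beta+c_i)^2
&=\beta\Bigl(3-\sum b_i-(n-1)\sum c_i^2\Bigr)\\
&\ge\beta\bigl(1+2y-Ay(1-y)\bigr)\\
&=\beta\Bigl(\bigl(1-(1+\sqrt3)y\bigr)^2+\bigl((1+\sqrt3)^2-A\bigr)y(1-y)\Bigr).
\end{align*}
Condition \eqref{eq:adm} says that $A<(1+\sqrt3)^2$. Thus the last expression has a positive minimum on $[0,1]$, which depends only on $n$ and $\lambda$.
\end{proof}

\section{A Morrey estimate for the scalar curvature}

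In this section $(M,g)$ is complete with $\lambda$-pinched flag curvature, and $\lambda$ is admissible. The letters $c,C$ denote positive constants depending only on $n$ and $\lambda$. We write $\av(p,r)$ for the mean value of $\Scal$ on the ball $B_r(p)$.

We recall two standard tools. The first is due to Li and Yau \cite{LY}. Since $\Ric\ge0$, the heat kernel $H$ satisfies, for $0<t_1<t_2$,
\begin{equation}\label{eq:LY1}
H(p,y,t_1)\le\Bigl(\frac{t_2}{t_1}\Bigr)^{n/2}\exp\Bigl(\frac{d(x,y)^2}{4(t_2-t_1)}\Bigr)H(p,x,t_2).
\end{equation}
Moreover
\begin{equation}\label{eq:LY2}
\frac{c}{\vol B_{\sqrt t}(p)}\le H(p,y,t)\le\frac{C}{\vol B_{\sqrt t}(p)}\qquad\text{for }y\in B_{\sqrt t}(p).
\end{equation}

The second is Hessian comparison. Since $K\ge0$, the function $\rho=\frac12d(p,\cdot)^2$ is semiconcave, and its distributional Hessian is a measure bounded above by $g$. The contracted Bianchi identity says that $\dv E=0$, so $\dv(E\nabla f)=\langle E,\nabla^2f\rangle$. If $\Phi$ is a convex nonincreasing $C^2$ function, the bounds $q^2wg\le E\le wg$ therefore give
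\begin{equation}\label{eq:comp}
\dv\bigl(E\,\nabla\Phi(\rho)\bigr)\ge w\bigl(n\Phi'(\rho)+2q^2\rho\,\Phi''(\rho)\bigr)
\end{equation}
in the sense of measures. The same holds with $E+\delta g$ and $w+\delta$ in place of $E$ and $w$, for any constant $\delta>0$.

\begin{lemma}\label{twopoint}
Let $\Omega\subset M$ be a compact domain with smooth, possibly empty, boundary. Let $a$ be a Lipschitz symmetric tensor on $\Omega$ whose eigenvalues satisfy \eqref{eq:key}. Let $s>0$, and let $u\ge0$ be a classical solution of $\partial_tu=\langle a,\nabla^2u\rangle$ on $\Omega\times[s,\infty)$ which vanishes on $\partial\Omega$. If $u(\cdot,s)\le H(p,\cdot,s)$, then
\[
u(y,t)\le\gamma^{n/2}\,(t/s)^{\kappa}\,H(p,y,\gamma t)\qquad\text{for all }t\ge s.
\]
\end{lemma}

\begin{proof}
Fix $\delta>0$ and $t_1>s$. The function $h(x,t)=H(p,x,\gamma t)+\delta$ solves $\partial_th=\gamma\Delta h$. On $M\times\Omega\times[s,t_1]$ consider
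\[
G(x,y,t)=\frac{u(y,t)}{h(x,t)}\exp\Bigl(-\frac{d(x,y)^2}{4\theta t}\Bigr)\Bigl(\frac st\Bigr)^{\kappa+\delta}.
\]
It suffices to prove $G\le\gamma^{n/2}$, since we can then put $x=y$ and let $\delta\to0$. At $t=s$ this is \eqref{eq:LY1} for the times $s$ and $\gamma s$. Also $G$ vanishes for $y\in\partial\Omega$ and tends to zero as $x\to\infty$. So if the bound fails, $G$ has a positive maximum at some $(x,y,t)$ with $t>s$ and $y\notin\partial\Omega$.

Put $v=\log u$ and $\varphi=\log h$. Let $\sigma\colon[0,1]\to M$ be a minimal geodesic from $x$ to $y$, and identify the tangent spaces along it by parallel transport. Given vectors $X,Y$, let
\[
V(\tau)=(1-\tau)X+\tau Y,\qquad\sigma_z(\tau)=\exp_{\sigma(\tau)}\bigl(zV(\tau)\bigr),\qquad\mathcal E(z)=\int_0^1|\sigma_z'|^2\,d\tau.
\]
Then $d(\sigma_z(0),\sigma_z(1))^2\le\mathcal E(z)$, with equality at $z=0$. Hence
\[
z\longmapsto v(\sigma_z(1),t)-\varphi(\sigma_z(0),t)-\frac{\mathcal E(z)}{4\theta t}
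\]
has a local maximum at $z=0$. The variation formulas and $K\ge0$ give
\[
\mathcal E'(0)=2\langle\sigma',Y-X\rangle,\qquad\mathcal E''(0)\le2|Y-X|^2.
\]
It follows that $\nabla v(y)=\nabla\varphi(x)=\xi$, where $\xi=\sigma'/(2\theta t)$, and that
\[
\nabla^2v(Y,Y)-\nabla^2\varphi(X,X)\le\frac{|Y-X|^2}{2\theta t}.
\]
Let $e_i$ be an orthonormal eigenbasis of $a(y)$. Take $X=\sqrt\gamma\,e_i$ and $Y=\sqrt{a_i}\,e_i$, and sum over $i$. By \eqref{eq:key},
\[
\langle a,\nabla^2v\rangle-\gamma\Delta\varphi\le\frac\kappa t.
\]
Finally $\partial_t\log G\ge0$ at the maximum. Since $d(x,y)^2/(4\theta t^2)=\theta|\xi|^2$ and $a\le g$, we obtain
\begin{align*}
0&\le\langle a,\nabla^2v\rangle+a(\xi,\xi)-\gamma\Delta\varphi-\gamma|\xi|^2+\theta|\xi|^2-\frac{\kappa+\delta}{t}\\
&\le(1-\gamma+\theta)|\xi|^2-\frac\delta t=-\frac\delta t,
\end{align*}
a contradiction.
\end{proof}

\begin{prop}\label{growth}
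For $p\in M$ and $0<r\le R$ we have $\av(p,r)\le C(R/r)^{2\kappa}\,\av(p,R)$.
\end{prop}

\begin{proof}
By volume comparison we may assume $R\ge2r$. For $\delta>0$ put
\[
E_\delta=E+\delta g,\qquad w_\delta=w+\delta,\qquad a=E_\delta/w_\delta.
\]
The tensor $a$ is locally Lipschitz. Adding $\delta$ moves the eigenvalues of $E/w$ towards $1$, and $a=g$ where the curvature vanishes. Thus the eigenvalues of $a$ satisfy \eqref{eq:key} everywhere.

Choose $\Omega$ as in Lemma \ref{twopoint}, containing $\overline{B_R(p)}$ in its interior. By Schauder theory the equation $\partial_tu=\langle a,\nabla^2u\rangle$ has a classical solution for $t\ge r^2$ with zero boundary values and initial value $\zeta H(p,\cdot,r^2)$. Here $0\le\zeta\le1$ is smooth, equals $1$ on $B_r(p)$, and is supported in the interior of $\Omega$. We have $u\ge0$ and
\[
w_\delta\,\partial_tu=\dv(E_\delta\nabla u).
\]

Let $z=\max(1-d(p,\cdot)^2/R^2,0)$ and $\psi=z^3$. By \eqref{eq:comp},
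\[
\dv(E_\delta\nabla\psi)\ge R^{-2}w_\delta\bigl(-6nz^2+24q^2z(1-z)\bigr)\ge-CR^{-2}w_\delta\psi.
\]
The last step holds because the bracket is nonnegative for small $z$. Consequently $m(t)=\int u\psi w_\delta$ satisfies
\[
m'(t)=\int u\,\dv(E_\delta\nabla\psi)\ge-CR^{-2}m(t),
\]
so that $m(r^2)\le Cm(R^2)$. Note that $\psi\ge(3/4)^3$ on $B_r(p)$. Using \eqref{eq:LY2} and Lemma \ref{twopoint} we get
\[
\frac{c}{\vol B_r(p)}\int_{B_r(p)}w_\delta\le m(r^2)\le Cm(R^2)\le\Bigl(\frac Rr\Bigr)^{2\kappa}\frac{C}{\vol B_R(p)}\int_{B_R(p)}w_\delta.
\]
Now let $\delta\to0$ and use \eqref{eq:w}.
\end{proof}

The next estimate bounds the mean value of $\Scal$ at the large scale.

\begin{prop}\label{upper}
If there is a point $o\in M$ with $d(o,p)=4R$, then $\av(p,R)\le CR^{-2}$.
\end{prop}

\begin{proof}
Let $\rho=\frac12d(o,\cdot)^2$, $k=n/q^2$ and $f=(R^2/\rho)^k$. On $B_{2R}(p)$ we have $2R^2\le\rho\le18R^2$. There $|\nabla f|\le C/R$, and by \eqref{eq:comp}
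\[
\dv(E\nabla f)\ge k\bigl(2q^2(k+1)-n\bigr)\frac{f}{\rho}\,w\ge cR^{-2}w.
\]
By Cheeger and Colding \cite{CC} there is a smooth function $0\le\chi\le1$, supported in $B_{2R}(p)$ and equal to $1$ on $B_R(p)$, with $|\Delta\chi|\le CR^{-2}$. Integration by parts gives
\[
cR^{-2}\int\chi^2w\le-2\int\chi\,E(\nabla\chi,\nabla f)\le CR^{-1}\int\chi\,|\nabla\chi|\,w.
\]
We apply in turn the Cauchy--Schwarz inequality, Lemma \ref{eigen} and the integrated Bochner formula:
\[
\int\chi^2w\le CR^2\int|\nabla\chi|^2w\le CR^2\int\Ric(\nabla\chi,\nabla\chi)\le CR^2\int(\Delta\chi)^2.
\]
The right hand side is at most $CR^{-2}\vol B_{2R}(p)\le CR^{-2}\vol B_R(p)$.
\end{proof}

The two propositions combine to give the following result, which contains Theorem \ref{global}(i).

\begin{corollary}\label{morrey}
If $M$ is noncompact, then it is flat. If $M$ is compact with diameter $D$, then
\[
\av(p,r)\le C\,r^{-2\kappa}D^{2\kappa-2}\qquad\text{for all }p\in M\text{ and }0<r\le D/8.
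\]
\end{corollary}

\begin{proof}
We have $\av(p,r)\le Cr^{-2\kappa}R^{2\kappa-2}$ whenever $R\ge r$ and some point has distance $4R$ from $p$. In the compact case take $R=D/8$. In the noncompact case let $R\to\infty$. As $\kappa<1$ this gives $\Scal\equiv0$, and hence $K\equiv0$.
\end{proof}

\section{From pointwise to global pinching}

Let $g(t)$ be a Ricci flow on a compact manifold. In moving frames the curvature satisfies $(\partial_t-\Delta)\Rm=Q(\Rm)$, where $Q(\Rm)=2(\Rm^2+\Rm^\#)$. Let $\cP$ be the closed convex cone of curvature operators with nonnegative complex sectional curvature. It is invariant under the ODE $\frac{d}{dt}\Rm=Q(\Rm)$, see \cite{BS1} and \cite[Theorem 1]{W}. Put
\[
S(t)=\max_M\Scal(\cdot,t),\qquad J(t)=\int_0^tS(\tau)\,d\tau.
\]
The errors in the following lemma are measured against the scalar curvature at the same point.

\begin{lemma}\label{cones}
There is a constant $c_0=c_0(n)$ with the following property. Suppose that $g(0)$ has $\lambda$-pinched flag curvature. Then, as long as $c_0J(t)\le1$,
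\begin{enumerate}
\item[(i)] $\dist(\Rm,\cC_\lambda)\le c_0J(t)\Scal$;
\item[(ii)] $\dist(\Rm,\cP)\le3\eps\Scal$, provided that $\dist(\Rm,\cP)\le\eps\Scal$ at $t=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Here $C$ depends only on $n$. Recall that $\Scal\ge0$ is a supersolution of the heat equation. Let $\phi$ be the distance from $\Rm$ to one of the two cones. At a point where $\phi>0$, let $R'$ be the nearest element of the cone and put $\nu=(\Rm-R')/\phi$. Extend $\nu$ by parallel transport along radial geodesics, and keep it constant in time in the moving frame. Then $\langle\Rm,\nu\rangle$ touches $\phi$ from below at the given point. Thus, in the barrier sense,
\begin{equation}\label{eq:dist}
(\partial_t-\Delta)\phi\le\langle Q(\Rm),\nu\rangle.
\end{equation}

(i) For the cone $\cC_\lambda$ the operator $R'$ has nonnegative sectional curvature, so $|R'|\le C\Scal(R')$ and $|\Rm|\le C(\Scal+\phi)$. Put $\Psi=\phi-c_0J\Scal$. Where $\Psi>0$ we have $0<\phi\le\Psi+\Scal$, and therefore
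\[
(\partial_t-\Delta)\Psi\le C(\Scal^2+\Psi^2)-c_0S\Scal\le C\Psi^2
\]
if $c_0\ge C$. Since $\Psi=0$ initially, the maximum principle gives $\Psi\le0$. In particular $\phi\le\Scal$, and $|\Rm|\le C\Scal$ with $C$ independent of $c_0$.

(ii) For the cone $\cP$, invariance gives $\langle Q(R'),\nu\rangle\le0$. Since $|R'|\le|\Rm|$, it follows from \eqref{eq:dist} that
\begin{equation}\label{eq:distP}
(\partial_t-\Delta)\phi\le|Q(\Rm)-Q(R')|\le C|\Rm|\,\phi.
\end{equation}
After enlarging $c_0$ the right hand side is at most $c_0S\phi$. Comparison with the supersolution $\eps e^{c_0J}\Scal$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}(ii)]
Rescale so that $D=1$. After increasing $\lambda'$ we may assume that it is admissible. Let $\kappa=\kappa(n,\lambda')$. Constants now depend on $n,\lambda,\lambda'$. Since $\cC_\lambda\setminus\{0\}$ lies in the interior of $\cC_{\lambda'}$, we can fix $0<\eta\le\min(\frac12,\frac1{c_0})$ such that
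\[
\dist(\Rm,\cC_\lambda)\le c_0\eta\Scal\quad\text{implies}\quad\Rm\in\cC_{\lambda'}.
\]
As $g$ is not flat, the strong maximum principle gives $\Scal>0$ for $t>0$.

\smallskip
\noindent{\bf Claim 1.} \emph{Suppose that the flow exists on $[0,t_1]$, where $0<t_1\le1$, and that}
\begin{equation}\label{eq:boot}
J(t)\le\eta,\qquad tS(t)\le1
\end{equation}
\emph{on this interval. Then $S(t)\le C_1t^{-\kappa}$ on $(0,t_1]$, with $C_1=C_1(n,\lambda')$.}
\smallskip

By Lemma \ref{cones} each $g(t)$ has $\lambda'$-pinched flag curvature. Hence $|\Rm|\le C\Scal$ and $0\le\Ric\le\frac12\Scal\,g(t)$. It follows that $e^{-\eta}g\le g(t)\le g$, so the diameter stays between $\frac12$ and $1$.

Let $t^\kappa\Scal(x,t)$ attain its maximum over $M\times[0,t_1]$ at $(x_0,t_0)$. Then $t_0>0$, and on $[t_0/2,t_0]$ we have $|\Rm|\le CS(t_0)\le C/t_0$. Shi's estimate \cite{Sh} yields $|\nabla\Rm|\le CS(t_0)/\sqrt{t_0}$ at time $t_0$. Thus $\Scal(\cdot,t_0)\ge\frac12S(t_0)$ on the $g(t_0)$-ball of radius $r=c\sqrt{t_0}$ about $x_0$, where we may take $c\le\frac1{16}$. Corollary \ref{morrey}, applied to $g(t_0)$, gives $\frac12S(t_0)\le Cr^{-2\kappa}$. This bounds $t_0^\kappa S(t_0)$ and proves the claim.

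Now fix $T\le1$ with $C_1T^{1-\kappa}\le\frac12(1-\kappa)\eta$. The inequalities \eqref{eq:boot} hold for small $t$. If they hold up to a time $t_1\le T$, then Claim 1 improves them to $J\le\eta/2$ and $tS\le\frac14$, and it keeps the curvature bounded. By continuity the flow exists on $[0,T]$ and satisfies \eqref{eq:boot} there. In particular it has $\lambda'$-pinched flag curvature.

\smallskip
\noindent{\bf Claim 2.} \emph{At time $T$ we have $\max\Scal\le C\min\Scal$.}
\smallskip

Let $h$ solve $\partial_th=\Delta_{g(t)}h$ on $[T/2,T]$ with $h=\Scal$ at time $T/2$. Since $0\le2|\Ric|^2\le S\Scal$, we have $h\le\Scal\le e^\eta h$. So it suffices to prove the claim for $h$, and we follow the method of \cite{LY}. The function $f=\log h$ satisfies $\partial_tf=\Delta f+|\nabla f|^2$ and
\begin{align*}
(\partial_t-\Delta)\Delta f-2\langle\nabla f,\nabla\Delta f\rangle
&=2|\nabla^2f|^2+2\langle\Ric,\nabla^2f\rangle+2\Ric(\nabla f,\nabla f)\\
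&\ge\tfrac1n(\Delta f)^2-|\Ric|^2.
\end{align*}
By Claim 1, $|\Ric|\le C$ on $[T/2,T]$. The maximum principle gives $\Delta f\ge-\frac{n}{t-T/2}-C$. Hence $\partial_tf\ge|\nabla f|^2-C$ on $[3T/4,T]$.

Any two points of $M$ are joined by a curve $\sigma\colon[3T/4,T]\to M$ with $|\sigma'|_{g(t)}\le4/T$. Along it $\frac{d}{dt}f(\sigma(t),t)\ge-C-\frac14|\sigma'|^2$. Therefore
\[
\max h(\cdot,T)\le\max h(\cdot,3T/4)\le C\min h(\cdot,T).\qedhere
\]
\end{proof}

Note that $c_0J\le1$ on the time interval just constructed, so Lemma \ref{cones}(ii) applies there. We take $\lambda'=\lambda/2$, rescale the final metric so that $\max\Scal=1$, and use \eqref{eq:square}. This gives the following statement.

\begin{corollary}\label{metric}
For admissible $\lambda$ there is an $A=A(n,\lambda)$ such that every complete nonflat $(M^n,g)$ with $\lambda$-pinched flag curvature is compact and carries a metric $\tilde g$ with $A^{-1}\le K\le A$. If $\dist(\Rm_g,\cP)\le\eps\Scal_g$, then in addition $\dist(\Rm_{\tilde g},\cP)\le3\eps$.
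\end{corollary}

\begin{proof}[Proof of Corollary \ref{finite}]
By Myers' theorem $\tilde g$ has bounded diameter. If $n$ is even, the theorems of Synge and Klingenberg \cite{K} bound its injectivity radius below by $\pi/(2\sqrt A)$, and Cheeger's finiteness theorem \cite{C} applies.

If $n\ge5$ is odd, then $\frac{n-3}{4n-9}\ge\frac2{11}$ is admissible. Under this pinching the second Betti number vanishes \cite[Theorem 5.1]{NW}, so $\pi_2(M)$ is finite. By Petrunin and Tuschmann \cite{PTu} (see also \cite{FR}), closed simply connected $n$-manifolds with finite $\pi_2$ and with given bounds on $|K|$ and the diameter have finitely many diffeomorphism types.
\end{proof}

\section{Pointwise pinching below one quarter}

Call a manifold \emph{standard} if it satisfies the conclusion of Theorem \ref{main}. One cannot simply feed Theorem \ref{global} into the results of \cite{NW}, because our constant $C$ depends on the loss $\lambda-\lambda'$, while the loss permitted there depends on $C$. We use instead the distance to $\cP$, which by Corollary \ref{metric} can be made small with $A$ fixed. The next proposition is a variant of the arguments in \cite{PT} and \cite[Section 6]{NW}.

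\begin{prop}\label{limit}
Given $n\ge4$ and $A\ge1$ there is an $\eps_0>0$ such that every compact $n$-manifold with $A^{-1}\le K\le A$ and $\dist(\Rm,\cP)\le\eps_0$ is standard.
\end{prop}

\begin{proof}
Otherwise there are nonstandard manifolds $(M_k,g_k)$ with $A^{-1}\le K\le A$ and $\dist(\Rm,\cP)\le\eps_k\to0$. By the maximum principle there is a $\tau=\tau(n,A)>0$ such that their Ricci flows exist on $[0,3\tau]$ with $(2A)^{-1}\le K\le2A$. By \eqref{eq:distP} they satisfy $\dist(\Rm,\cP)\le C\eps_k$. Shi's estimates bound all derivatives of the curvature on $[\tau,3\tau]$. Since $M_k$ is not a spherical space form, \cite{BS1} provides a point $x_k$ at which some complex sectional curvature of $g_k(2\tau)$ is less than $1/k$.

We pass to a smooth subsequential limit $(N,g(t))$, $t\in(\tau,3\tau)$, using \cite{H}. If $n$ is odd, we first pull back the flows to a fixed small ball $N\subset\R^n$ by the exponential map of $g_k(2\tau)$ at $x_k$. If $n$ is even, the injectivity radii are bounded below, as in the proof of Corollary \ref{finite}. We then take the global limit, so that $N$ is compact and diffeomorphic to $M_k$ for large $k$. In both cases $g(t)$ is a Ricci flow with positive sectional curvature and nonnegative complex sectional curvature, and $g(2\tau)$ has a complex plane of curvature zero.

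The strong maximum principle of Brendle and Schoen \cite{BS2} (see also \cite[Appendix]{W}) states that for such a flow the set of complex planes of curvature zero is invariant under parallel transport. Its proof is local, so it does not require completeness. We deduce that the restricted holonomy group of $g(2\tau)$ is not $\SO(n)$. Otherwise the average of $\Rm$ over $\SO(n)$ would vanish on a complex plane, although it is a positive multiple of the identity.

Since $K>0$, the restricted holonomy is irreducible and the metric is not Ricci flat. By Berger's holonomy theorem \cite[Chapter 10]{Be}, the universal cover $\tilde N$ of $(N,g(2\tau))$ is locally symmetric of rank one, or quaternionic K\"ahler with $n\ge8$, or has holonomy $\mathsf U(n/2)$.

\smallskip
\noindent{\bf Case 1.} \emph{$n$ is odd.} Only the first possibility remains. Then $N$ has constant curvature and holonomy $\SO(n)$, a contradiction.

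\smallskip
\noindent{\bf Case 2.} \emph{$n$ is even, and $\tilde N$ is symmetric or quaternionic K\"ahler.} A compact quaternionic K\"ahler manifold of positive sectional curvature is homothetic to $\HP^{n/4}$, by another theorem of Berger \cite[Chapter 14]{Be}. Thus $\tilde N$ is a compact rank one symmetric space and $N$ is standard, a contradiction.

\smallskip
\noindent{\bf Case 3.} \emph{$n=2m$, and $\tilde N$ has holonomy $\mathsf U(m)$.} A compact K\"ahler manifold of positive sectional curvature is biholomorphic to $\CP^m$ \cite{Mo,SY}. By Synge's theorem the deck group is trivial or generated by an involution $\iota$. The only parallel complex structures on $\tilde N$ are the given one and its negative, so $\iota$ is holomorphic or antiholomorphic. It is therefore induced by a linear or antilinear map of $\C^{m+1}$ whose square is a scalar. After rescaling the map, this square is $\pm1$. The map then has finite order, and averaging produces a Hermitian norm which it preserves. Hence $\iota$ is an isometry of a Fubini--Study metric. Again $N$ is standard, a contradiction.
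\end{proof}

Corollary \ref{metric} and Proposition \ref{limit} together give a result which is more general than Theorem \ref{main}.

\begin{theorem}\label{general}
For admissible $\lambda$ there is an $\eps_1=\eps_1(n,\lambda)>0$ such that every complete nonflat $n$-manifold with $\lambda$-pinched flag curvature and $\dist(\Rm,\cP)\le\eps_1\Scal$ is standard.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
As $\eps\searrow0$, the compact sets $\cC_{(1-\eps)/4}\cap\{\Scal=1\}$ decrease to $\cC_{1/4}\cap\{\Scal=1\}$. The latter set lies in $\cP$ by the theorem of Ni and Wilking \cite[Theorem 1.1]{NW}. So there is an $\eps\in(0,\frac15]$ such that
\[
\dist(\Rm,\cP)\le\eps_1(n,\tfrac15)\Scal\qquad\text{on }\cC_{(1-\eps)/4}\subset\cC_{1/5}.
\]
Now apply Theorem \ref{general} with $\lambda=\frac15$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orbifold}]
We check that each step of the odd dimensional proof applies to a compact orbifold. The maximum principle, integration by parts, linear parabolic theory, and the existence, extension and derivative estimates for the Ricci flow hold as on a closed manifold, by working in orbifold charts.

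A minimal segment lifts to a geodesic in a chain of charts, and the variations $\sigma_z$ can be formed there. This justifies Lemma \ref{twopoint}, with $\Omega=M$. Taking $X=0$ in these variations gives the Hessian comparison behind \eqref{eq:comp}. Volume comparison for orbifolds is proved in \cite{Bo}. The Li--Yau inequality $\Delta\log f\ge-\frac n{2t}$ for positive solutions of the heat equation follows from the maximum principle. Together with volume comparison it yields \eqref{eq:LY1} and \eqref{eq:LY2} in the usual way.

The cutoff function in Proposition \ref{upper} can be constructed as follows. Let $0\le\chi_0\le1$ be $\frac2R$-Lipschitz, equal to $1$ on $B_R(p)$ and to $0$ outside $B_{3R/2}(p)$. Let $f=e^{t\Delta}\chi_0$ with $t=R^2/(128n)$. Since $\Ric\ge0$ we have $|\nabla f|\le2/R$. Since $\Delta d^2\le2n$ we have $|f-\chi_0|\le\frac2R\sqrt{2nt}=\frac14$. The Li--Yau inequality for $f$ and $1-f$ gives $|\Delta f|\le\frac n{2t}$. Now compose $f$ with a fixed smooth function which is $0$ on $[0,\frac14]$ and $1$ on $[\frac34,1]$.

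Thus Corollary \ref{metric} holds for compact orbifolds. A compact orbifold of positive complex sectional curvature carries a metric of constant positive curvature, by \cite{BS1} and \cite[Proposition 5.2]{BW}; see \cite[Section 6]{NW}. So a sequence of counterexamples again provides points $x_k$ as in Proposition \ref{limit}, and by density we may take them to be regular. The flows pulled back by the exponential maps are smooth flows on a ball in $\R^n$. Case 1 then gives the same contradiction, and we conclude as in the proof of Theorem \ref{main}.
\end{proof}

\begin{remark}
\begin{enumerate}
\item[a)] The constants of Sections 2--4 are effective, but Proposition \ref{limit} is not, so we obtain no explicit value of $\eps$. We do not know whether $\eps$ can be chosen independently of $n$. For the homeomorphism type of simply connected odd dimensional manifolds under global pinching, this is possible by \cite{AM}.
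\item[b)] We have not proved Theorem \ref{global} for all $\lambda>0$. Condition \eqref{eq:adm} serves only to make the exponent in Proposition \ref{growth} smaller than $2$, and we do not expect it to be sharp.
\item[c)] Theorem \ref{main} fails for even dimensional orbifolds, because of the weighted projective spaces in \cite[Section 6]{NW}. The classification of such orbifolds without a scalar curvature bound is not treated here.
\end{enumerate}
\end{remark}

\end{document}
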